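\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wlin}{w^{\mathrm{lin}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

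\begin{document}

\title{Counting $abc$ Triples and Campana Points over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field with constant field $\FF_q$. We show that $K$ contains $O(q^{s-d+\eps d})$ separable functions of degree $d$ which take the values $0,1,\infty$ at no more than $s$ points. This settles the analogue over $\FF_q(t)$ of Mazur's conjecture on the number of $abc$ triples, for all exponents and all $q$. Moreover, we obtain an asymptotic formula for the number of separable Campana points on every tame Fano orbifold given by $\PP^1$ with three marked rational points. In particular, this answers the function field version of Poonen's question on squareful solutions of $a+b=c$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{intro}

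Throughout, $K$ is the function field of a smooth, projective, geometrically connected curve $C$ of genus $g$ over a finite field $k=\FF_q$ of characteristic $p$.

\subsection{Mazur's conjecture}
\label{mazur}

The $abc$ conjecture says that coprime solutions of $a+b=c$ with a very small radical are finite in number. Mazur \cite{Maz} predicted what happens beyond this threshold. Let $\alpha_0,\alpha_1,\alpha_\infty\in(0,1]$ have sum $\alpha>1$. Then the number of coprime integer solutions of size at most $B$ with
$$
\rad(a)\le|a|^{\alpha_0},\qquad \rad(b)\le|b|^{\alpha_1},\qquad \rad(c)\le|c|^{\alpha_\infty}
$$
should be $B^{\alpha-1+o(1)}$. Kane \cite{Kan} proved this for $\alpha\ge2$. The difficult part is the upper bound. For $\alpha$ close to $1$, the first power savings over the trivial estimate are due to Bernert, Browning, Lichtman and Ter\"av\"ainen \cite{BBLT}, and they are far from the predicted exponent.

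\subsection{Campana points}
\label{campana}

Fix integers $m_0,m_1,m_\infty\ge2$. The Campana points of the orbifold $\big(\PP^1,\sum_P(1-\frac1{m_P})[P]\big)$, where $P$ runs through $0,1,\infty$, are the coprime solutions of $a+b=c$ whose three terms are $m_0$-full, $m_1$-full and $m_\infty$-full. The orbifold is Fano if
$$
\chi:=\frac1{m_0}+\frac1{m_1}+\frac1{m_\infty}-1>0,
$$
i.e.\ for the Platonic triples $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. In these cases, the Manin type conjecture of \cite{PSTVA} predicts the growth rate $B^{\chi}$.

This is open even for $(2,2,2)$, where the question goes back to Poonen \cite{Poo}. Browning and Van Valckenborgh \cite{BVV} conjectured an asymptotic formula $cB^{1/2}$. They proved the corresponding lower bound and the upper bound $O(B^{3/5+\eps})$. Heath-Brown \cite{HB26} lowered the exponent to $3/5-3/1555$. See \cite{BV} for bounds concerning other triples. Over function fields, Campana points on split toric varieties have been counted in \cite{Fai,CLT}, which covers $\PP^1$ with two marked points. We know of no earlier asymptotic formula for a Platonic triple over any global field.

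\subsection{Counting by the radical}
\label{radical}

For a non-constant $f\in K$ and $P\in\{0,1,\infty\}$, let $s_P(f)$ be the number of geometric points of $f^{-1}(P)$, and put $s(f):=\sum_Ps_P(f)$. If $K=k(t)$ and $f=a/c$ for coprime binary forms with $a+b=c$, then the $s_P(f)$ are the degrees of the three radicals. We call $f$ {\em separable} if $f\notin K^p$. The Mason--Stothers theorem states that $s(f)\ge\deg f+2-2g$ for such functions. Our main result is its counting version.

\begin{theorem}
\label{th-abc}
For every $\eps>0$ and all $d,s\ge1$ we have
$$
\#\{f\in K\setminus K^p\mid \deg f=d,\ s(f)\le s\}\;\ll_{K,\eps}\;q^{\,s-d+\eps d}.
$$
\end{theorem}

There is no restriction on $q$, $p$ or $g$. Together with an elementary lower bound, we obtain the analogue of Mazur's conjecture.

\begin{corollary}
\label{cor-mazur}
Let $K=k(t)$, and let $\alpha_0,\alpha_1,\alpha_\infty\in(0,1]$ have sum $\alpha>1$. Then the number of separable $f$ of degree $d$ with $s_P(f)\le\alpha_Pd$ for $P=0,1,\infty$ is $q^{(\alpha-1+o(1))d}$.
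\end{corollary}

\subsection{The asymptotic formula}
\label{asymptotic}

A non-constant $f\in K$ is a Campana point if every point of the divisor $f^*[P]$ has multiplicity at least $m_P$, for $P=0,1,\infty$. If $\chi>0$, then $N:=2/\chi$ is an integer, namely the order of the associated triangle group.

\begin{theorem}
\label{th-campanaIntro}
Assume that $\chi>0$ and $p\nmid m_0m_1m_\infty$. Then there is an $\eta>0$ such that the number of separable Campana points of degree $d$ equals
$$
c(d)\,q^{\chi d}+O\big(q^{(\chi-\eta)d}\big),
$$
where $c(d)>0$ depends only on $d$ modulo $N$. If $p>N$, then the word ``separable'' can be omitted.
\end{theorem}

Theorem~\ref{th-campana} also allows arbitrary local conditions at finitely many places, and its proof expresses $c(d)$ as a convergent sum of local volumes. We do not compare this sum with the constant proposed in \cite{CLTT}.

\begin{example}
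\label{ex-squareful}
Let $p\ge5$. The number of triples of coprime squareful binary forms of degree $d$ over $\FF_q$ with $a+b=c$ is asymptotic to $(q-1)\,c(d)\,q^{d/2}$. See (\ref{exSquareful}) for the constant. For $p=3$ the cubes alone give about $q^{2d/3}$ solutions when $3\mid d$, so they have to be removed.
\end{example}

\subsection{The method}
\label{method}

As in the determinant method \cite{BP,HB02}, we split the functions to be counted into congruence classes and look for auxiliary polynomials. Ours are polynomials in the Hasse derivatives of $f$. Each multiplicity with which $f$ can take a value $0$, $1$ or $\infty$ gives a local cyclic covering of $\PP^1$, and hence a coordinate system on the jet space in which the poles are simple. If almost all monomials have nearly the same degree, then a single polynomial behaves well in all these coordinate systems.

That weighted monomials in many jet variables have a large and concentrated degree underlies the work of Green--Griffiths \cite{GG} and Demailly \cite{Dem} on jet differentials. Polynomials in many Hasse derivatives with a cutoff for both weight and degree also appear in list decoding \cite{BCPZZ}. In a fixed characteristic, however, a single differential equation of high order can have far too many solutions. We therefore prove the concentration directly for the functions on an arbitrary, exponentially large subset of $K$. This step uses a compactness argument, and we obtain no explicit constant in Theorem~\ref{th-abc}. Since the method relies on derivatives, it gives nothing over number fields.

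\subsection{}
\label{plan}
Section~\ref{jets} attaches a density to a sequence of subsets of $K$ and describes their jets. In Section~\ref{upper} we construct the auxiliary function and prove Theorem~\ref{th-abc}. Section~\ref{coverings} counts Campana points on the twists of a Galois covering of $\PP^1$. Finally, Section~\ref{examples} contains the examples needed for Corollary~\ref{cor-mazur} and the constant in the squareful case.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Jets of Rational Functions}
\label{jets}

\subsection{Hasse derivatives}
\label{hasse}

Fix a separating element $t\in K$. The Hasse derivatives $D_j$ are defined by the Taylor homomorphism
$$
K\to K[[z]],\qquad h\mapsto\wt h=\sum_{j\ge0}(D_jh)\,z^j,
$$
which satisfies $\wt t=t+z$ and $D_0h=h$. There is an effective divisor $H=\sum_vH_v\,[v]$ such that
\begin{equation}
\label{eq-H}
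\begin{array}{ll}
D_j\cO_{C,v}\subseteq\cO_{C,v}&\text{for }v\notin\supp H,\\[0.5ex]
\ord_vD_jh\ge\ord_vh-jH_v&\text{for }v\in\supp H\text{ and }h\in K.
\end{array}
\end{equation}
Indeed, the first line holds wherever $t$ is regular and \'etale. At any place $v$, let $\pi\in K$ be a uniformizer. By Eisenstein's theorem on algebraic power series, the pole order of the $j$-th coefficient of $\wt\pi/\pi$ is $O(j)$. Expanding $\wt h$ in powers of $\wt\pi-\pi$ gives the second line for a suitable $H_v$. We choose $H$ such that $\deg H\ge2g+1$ and $t$ is regular and \'etale outside $H$, and we fix a place $v_0\in\supp H$.

For $h\in K^*$, let $R_h$ be the reduced divisor of its zeros and poles. Writing $h$ locally as a unit times a power of a uniformizer, we see that
\begin{equation}
\label{eq-logpoles}
\text{the poles of }D_jh/h\text{ are bounded by }j(H+R_h).
\end{equation}

Let $Q$ be a power of $p$. Every $f\in K$ can be written uniquely as $f=\sum_{0\le i<Q}t^iF_i$ with $F_i\in K^Q$. We put $F(f):=(F_0,\dots,F_{Q-1})$. The Taylor series of $F_i$ has the form $\sum_{b\ge0}F_{i,b}\,z^{Qb}$, and therefore
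\begin{equation}
\label{eq-blocks}
D_{Qb+j}f=\sum_{j\le i<Q}\binom ij\,t^{i-j}F_{i,b}\qquad(0\le j<Q).
\end{equation}
Thus the $b$-th block of $Q$ derivatives arises from $(F_{i,b})_i$ by an invertible linear map.

\subsection{The density of a sequence}
\label{density}

Consider a sequence of non-empty sets $X_\nu\subseteq K$, where $X_\nu$ consists of functions of degree $d_\nu\ge1$ and $d_\nu\to\infty$. Fix a non-principal ultrafilter on the indices. Limits in $\nu$ and the phrase ``for almost all $\nu$'' refer to this ultrafilter. We usually write $X$ and $d$ for $X_\nu$ and $d_\nu$.

Let $\bK$ be the ultrapower of $K$, and let $\bX\subseteq\bK$ be the ultraproduct of the $X_\nu$. The maps $D_j$ and $F$ extend to $\bK$ componentwise. By \L o\'s's theorem, finitely many rational expressions in the $D_jf$ with coefficients in $k$ have the same rank as functions $\bX\to\bK$ and as functions $X\to K$, for almost all $\nu$.

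Let $r_Q$ be the dimension of the Zariski closure of $F(\bX)$ in affine $Q$-space. It makes no difference whether the closure is taken over $\bK$ or over its subfield of $Q$-th powers. We define the {\em density} of the sequence as
$$
\theta:=\inf_Q\;r_Q/Q.
$$

\begin{lemma}
\label{lem-density}
We have $\lim_\nu\frac1d\log_q\#X\le2\theta$.
\end{lemma}

\begin{proof}
Fix $Q$. For almost all $\nu$, any $r_Q+1$ of the $F_i$ satisfy a non-trivial polynomial equation on $X$, with coefficients in $K$ and of degree bounded independently of $\nu$. Choose $Q$ places outside $H$ of degree $e:=\lfloor2d/Q\rfloor+1$. Every $f\in X$ is regular at one of them, say $v$. Since $t$ is \'etale at $v$, the $F_i$ are regular there, too.

If $f'\in X$ is also regular at $v$ and $F(f)\equiv F(f')$ modulo $v$, then $f-f'$ vanishes to order $Q$ at $v$. As $Qe>2d$, this forces $f=f'$. Scale the equations above so that they have non-zero reductions modulo $v$. These reductions define a variety of dimension at most $r_Q$ and of bounded degree over $\FF_{q^e}$. Hence $\#X\ll q^{e\,r_Q}$, uniformly in $\nu$.
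\end{proof}

\subsection{Free and dependent jets}
\label{free}

The next two lemmas say that a proportion of about $\theta$ of the derivatives is free on $\bX$.

\begin{lemma}
\label{lem-strata}
Fix $Q$. Then $\bX$ is a finite union of subsets $\bX'$ with the following property. There are a set $I$ of at most $r_Q$ indices and a polynomial $\Delta(F)$ without zeros on $\bX'$ such that, on $\bX'$, each $\Delta^{2b-1}F_{i,b}$ with $b\ge1$ is a polynomial over $\bK$ in
$$
F_0,\dots,F_{Q-1}\qquad\text{and}\qquad F_{i',b'}\quad(i'\in I,\ b'\ge1).
$$
It has degree $O(b)$ in the former variables and weight at most $b$ in the latter, where $F_{i',b'}$ has weight $b'$.
\end{lemma}

\begin{proof}
Take the closure of $F(\bX)$ over the field of $Q$-th powers. Its regular locus contains a point of $F(\bX)$. This point is rational, hence smooth. So there are a set $I$ with $\#I\le r_Q$ and $Q-\#I$ polynomials vanishing on $F(\bX)$ whose Jacobian determinant $\Delta$ with respect to the $F_i$, $i\notin I$, is non-zero at this point. Let $\bX'$ be given by $\Delta\ne0$. The complement has a smaller closure and is treated by Noetherian induction.

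Apply the Taylor homomorphism to these equations. Their coefficients become series in $z^Q$. The coefficient of $z^{Qb}$ expresses the Jacobian matrix times $(F_{i,b})_{i\notin I}$ through the $F_{i,b}$ with $i\in I$ and through products $F_{i_1,b_1}\cdots F_{i_l,b_l}$ with $1\le b_1,\dots,b_l<b$ and $\sum b_j\le b$. The coefficients are polynomials in $F$ of bounded degree. These products satisfy $\sum(2b_j-1)\le2b-2$. Cramer's rule and induction on $b$ now give the claim, with degree at most $c(2b-1)$ in $F$ for a constant $c$.
\end{proof}

\begin{lemma}
\label{lem-pivots}
Let $\eps>0$. For every sufficiently large $Q$, there is a set $\Sigma\subseteq\{1,\dots,Q-1\}$ such that the functions $D_jf/f$ with $j\in\Sigma$ satisfy no non-trivial polynomial equation over $\bK$ on $\bX$, and
$$
\#(\Sigma\cap[1,j])\ge\theta j-\eps Q\qquad\text{for all }j\le Q.
$$
\end{lemma}

\begin{proof}
Choose $Q_0$ with $r_{Q_0}\le(\theta+\eps/2)Q_0$ and apply Lemma~\ref{lem-strata} to it. Let $Q\ge Q_0$. By equation~\eqref{eq-blocks}, the jets $(D_jf)_{j<Q}$ of $\bX$ have a closure of dimension $r_Q\ge\theta Q$. Hence, for some $\bX'$, the closure of the jets of $\bX'$ has an irreducible component $W$ of this dimension. Both $f$ and $\Delta$ are non-zero in $\bK(W)$.

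Call $j$ free if $D_jf\in\bK(W)$ is transcendental over the field generated by the earlier derivatives. There are at least $\theta Q$ free indices. By Lemma~\ref{lem-strata} and equation~\eqref{eq-blocks}, each block $[bQ_0,(b+1)Q_0)$ contains at most $r_{Q_0}$ of them. So the number of free indices in $[1,j]$ is at least
$$
\theta Q-(\theta+\eps/2)(Q-j)-Q_0-1.
$$
Let $\Sigma$ consist of the free indices $j\ge1$. The corresponding $D_jf$ are algebraically independent over $\bK(f)$, and the claim follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Upper Bound}
\label{upper}

\subsection{Functions in a congruence class}
\label{class}

We will deduce Theorem~\ref{th-abc} from the following statement.

\begin{theorem}
\label{th-class}
Fix an integer $L\ge1$ and a real number $\rho>0$. Let $X\subseteq K$ be a set of functions of degree $d\ge1$, let $\Phi\supseteq\supp H$ be a finite set of places, and let $0\le\mu\le4d$ be an integer. Assume the following.
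\begin{enumerate}
\item[(a)] For $f,f'\in X$, the quotients $f/f'$ and $(f-1)/(f'-1)$ are units at all places of $\Phi$, and they are congruent to $1$ modulo $\mathfrak m_{v_0}^{\mu}$.
\item[(b)] Outside $\Phi$, every $f\in X$ takes the values $0,1,\infty$ only with multiplicities which are prime to $p$ and at most $L$, and altogether at no more than $d+\mu\deg v_0-\rho d$ geometric points.
\end{enumerate}
Then $\#X\le q^{o(d)}$ as $d\to\infty$, uniformly in $X$, $\Phi$ and $\mu$.
\end{theorem}

The proof occupies (\ref{ring})--(\ref{product}). If the theorem fails, then there is a sequence of such sets with $d\to\infty$ and with $\frac1d\log\#X$ bounded away from zero. We fix this sequence. By Lemma~\ref{lem-density}, its density $\theta$ is positive.

\subsection{The ring of auxiliary functions}
\label{ring}

On $X$ we have the $K$-valued functions
$$
u:=\frac f{f-1}\qquad\text{and}\qquad y_j:=\frac{D_jf}f\quad(j\ge1).
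$$
With $y:=\sum_{j\ge1}y_jz^j$, they satisfy
\begin{equation}
\label{eq-y}
1+y=\frac{\wt f}f\qquad\text{and}\qquad1+uy=\frac{\wt f-1}{f-1}.
\end{equation}
We also treat the coefficients of our polynomials as variables, so that all linear algebra takes place over $k$. Fix $f_*\in X$. By Riemann--Roch, there is a non-zero $\Pi\in H^0(3dH)$ vanishing at all places outside $H$ where $f_*$ takes a value $0$, $1$ or $\infty$. Put
$$
x_1:=u,\qquad x_2:=u^{-1},\qquad x_3:=\Pi^{-1},
$$
and let $x_4,\dots,x_\kappa$ be a basis of $H^0(H)$. We give $x_i$ the weight $\omega_i$, where $\omega_1=\omega_2=\omega_3=1/3$ and $\omega_i=1/(12d)$ for $i\ge4$. For every $f\in X$, the pole divisor of $x_i(f)$ satisfies
\begin{equation}
\label{eq-heights}
\deg\,(x_i(f))_\infty\le12\,\omega_i\,d\deg H.
\end{equation}

Let $h$ be $f_*$ or $f_*-1$, and write $h/\wt h=\sum_jc_jz^j$. By \eqref{eq-logpoles}, we have $\Pi^jc_j\in H^0(4djH)$. Since $\deg H\ge2g+1$, the section ring of $H$ is generated in degree one \cite{Mum}. Hence
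\begin{equation}
\label{eq-cj}
c_j\text{ is a polynomial over }k\text{ in }x_3,\dots,x_\kappa\text{ of weight at most }2j/3.
\end{equation}

Now let $R:=k[x_1,\dots,x_\kappa,y_1,y_2,\dots]$ be the polynomial ring in formal variables of the same names. It maps to the ring of functions $X\to K$. The {\em length} of a monomial is its total degree in the $y_j$. A sequence $w=(w_j)$ of real numbers $w_j\ge j$ assigns weights to the $y_j$, and thus a weight $w(b)$ to each monomial $b\in R$. We denote by $E(w,M)$ the $k$-vector space of functions on $X$ spanned by the monomials of weight at most $M$.

Let $\rk(w,M)$ be the dimension of the $K$-span of the functions $u^iy^a$ with $|i|\le3M$ and $\sum a_jw_j\le M$, where $y^a=\prod y_j^{a_j}$. This span contains $E(w,M)$, and evaluation at $\rk(w,M)$ suitable elements of $X$ is injective on it. By \eqref{eq-logpoles} and \eqref{eq-heights}, the values of $E(w,M)$ at a given $f$ are sections of one divisor of degree $O(Md)$. Using the standard bound for the number of partitions, we obtain
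\begin{equation}
\label{eq-rank}
\dim_kE(w,M)\;\ll\;d\,(M+1)\rk(w,M)\;\ll\;d\,e^{O(\sqrt M)}.
\end{equation}

\subsection{The partition function}
\label{partition}

For a parameter $T\ge1$ we define
\begin{equation}
\label{eq-Z}
Z(w):=\frac1T\int_0^\infty\dim_kE(w,M)\,e^{-M/T}\,dM\;=\;\max_{\cB}\sum_{b\in\cB}e^{-w(b)/T}.
\end{equation}
Here $\cB$ runs through the sets of monomials which are linearly independent over $k$ as functions on $X$. The equality holds because such a set has at most $\dim E(w,M)$ elements of weight at most $M$, and a greedy choice attains this bound for all $M$ simultaneously.

The monomials in $x_4,\dots,x_\kappa$ of weight at most $1$ span $H^0(12dH)$, which has dimension at least $d$. Thus, for any set of monomials $y^a$ which are linearly independent over $K$ on $X$,
\begin{equation}
\label{eq-Zlower}
Z(w)\ge\frac d3\sum_ae^{-w(y^a)/T}.
\end{equation}
In particular, $Z(w)\ge d/3$. By \eqref{eq-rank}, there is an $M_0=M_0(T)$, independent of $\nu$ and $w$, such that the interval $[0,M_0]$ contributes at least half of the integral in \eqref{eq-Z}.

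For $0<\delta<1/3$ and $\lambda\le2$, we consider the weights
$$
\wlin_j:=4j\qquad\text{and}\qquad w^\lambda_j:=\max(3j,\,4j-\delta T)-\lambda.
$$

\begin{lemma}
\label{lem-gap}
Fix $\delta$, and let $T$ be sufficiently large. Then, for almost all $\nu$,
$$
\log Z(w^0)-\log Z(\wlin)\;\ge\;\frac{\theta\delta T}5\log\frac1{3\delta}.
$$
\end{lemma}

\begin{proof}
Put $\mathbf Z(w):=\lim_\nu Z(w)/d$ and $\gamma(x):=-\log(1-e^{-x})$. The function $\gamma$ is positive, decreasing and integrable on $(0,\infty)$.

We first bound $\mathbf Z(\wlin)$ from above. Fix $Q$ and one of the sets $\bX'$ of Lemma~\ref{lem-strata}. Multiply the functions $u^iy^a$ defining $\rk(\wlin,M)$ by $(f(f-1)\Delta)^{\lceil4M\rceil}$. By equation~\eqref{eq-blocks}, they become polynomials of degree $O(M+1)$ in $F$ and of weight at most $M/(4Q)$ in the $F_{i,b}$ with $i\in I$ and $b\ge1$. The number of monomials of this weight in the latter variables is at most
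$$
e^{M/(T+1)}\prod_{b\ge1}\big(1-e^{-4Qb/(T+1)}\big)^{-r_Q}.
$$
Summing over the sets $\bX'$, we get
$$
\lim_\nu\rk(\wlin,M)\ll(M+1)^Q\,e^{M/(T+1)}\exp\Big(\frac{r_Q}Q(T+1)\int_0^\infty\gamma(4x)\,dx\Big),
$$
with a constant independent of $M$ and $T$. We insert this into \eqref{eq-rank} and \eqref{eq-Z}. The limit passes through the integral because the tails are uniformly small, and because the possible jumps of $\rk(\wlin,M)$ form a discrete set independent of $\nu$. The integration over $M$ contributes a factor polynomial in $T$. Since $Q$ was arbitrary,
$$
\limsup_{T\to\infty}\frac1T\log\mathbf Z(\wlin)\le\theta\int_0^\infty\gamma(4x)\,dx.
$$

For the lower bound, fix $A\ge1$ and $\eps>0$. Choose $Q\in[AT,pAT]$, and take $\Sigma$ from Lemma~\ref{lem-pivots}. Applying \eqref{eq-Zlower} to finite sets of monomials in the $y_j$ with $j\in\Sigma$ yields
$$
\log\mathbf Z(w^0)\ge\sum_{j\in\Sigma}\gamma(w^0_j/T)-\log3.
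$$
The $i$-th element of $\Sigma$ is at most $\lceil(i+\eps Q)/\theta\rceil$, as long as this number does not exceed $Q$. Letting first $T\to\infty$, then $\eps\to0$, and then $A\to\infty$, we find
$$
\liminf_{T\to\infty}\frac1T\log\mathbf Z(w^0)\ge\theta\int_0^\infty\gamma\big(\max(3x,4x-\delta)\big)\,dx.
$$
The two integrals differ by $\frac1{12}\int_0^{3\delta}\gamma(x)\,dx$. Since $\gamma(x)\ge\log(1/x)$, this is at least $\frac\delta4\log\frac1{3\delta}$.
\end{proof}

\subsection{Concentration}
\label{concentration}

We call a $k[x_1,\dots,x_\kappa]$-algebra endomorphism $\sigma$ of $R$ {\em admissible} if each $\sigma(y_j)-y_j$ is a linear combination of monomials $x^ey_{j_1}\cdots y_{j_l}$ such that $j_1,\dots,j_l<j$, their sum $j'$ is at most $j$, and $x^e$ has weight at most $j-j'+\max(l-1,0)$.

The function $\max(3j,4j-\delta T)$ is convex and vanishes at $0$, so it is superadditive. It follows that such a monomial has $w^\lambda$-weight at most $w_j^\lambda$ for all $\lambda\in[1,2]$, whatever $\delta$ and $T$ are. Moreover, $\sigma$ is triangular and hence injective. Thus $\sigma$ restricts to an automorphism of the finite dimensional space of polynomials of $w^\lambda$-weight at most $M$.

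For $n\ge1$ and $0<\eps<1/3$, we call a monomial {\em $(n,\eps)$-typical} if its length differs from $n$ by at most $3\eps n$ and the exponent of each $x_i$ is at most $\eps n/\omega_i$.

\begin{lemma}
\label{lem-aux}
Given $0<\eps<1/3$ and $J\ge1$, there is an $M_0$ such that the following holds for almost all $\nu$. For any $J$ admissible endomorphisms, there are an $n\ge1$ and a non-zero function $\Psi:X\to K$ which, for each of these endomorphisms $\sigma$, is a $k$-linear combination of functions $\sigma(x^ey^a)$, where $x^ey^a$ is $(n,\eps)$-typical and $\sum ja_j\le M_0$.
\end{lemma}

\begin{proof}
Choose $A\ge1$ with $2e^{-\eps A}<1/(4J)$, then $B\ge4A/\eps$ with $\kappa e^{-\eps B}<1/(4J)$, and then $\delta$ with $\frac\theta{10}\log\frac1{3\delta}\ge B$. Finally, take $T\ge2/\delta$ as in Lemma~\ref{lem-gap}, and let $M_0=M_0(T)$.

By \eqref{eq-Z}, the function $\Lambda(\lambda):=\log Z(w^\lambda)$ is increasing and convex on $(-\infty,2]$, and hence continuous for $\lambda<2$. We claim that
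\begin{equation}
\label{eq-slope}
\Lambda(\lambda')-\Lambda(\lambda)\ge B(\lambda'-\lambda)\qquad\text{for }1\le\lambda\le\lambda'\le2.
\end{equation}
Let $\cB$ attain the maximum for $w^\lambda$, and give $b\in\cB$ the probability $e^{-w^\lambda(b)/T}/Z(w^\lambda)$. For any other weight $w'$, Jensen's inequality gives
$$
\log Z(w')-\Lambda(\lambda)\ge\mathbb E\big[w^\lambda(b)-w'(b)\big]/T.
$$
Let $\bar n$ be the expected length. Taking $w'=\wlin$ and using $\wlin_j-w_j^\lambda\le2\delta T$, we obtain
$$
2\delta\bar n\ge\Lambda(\lambda)-\log Z(\wlin)\ge\Lambda(0)-\log Z(\wlin).
$$
So $\bar n\ge BT$ by Lemma~\ref{lem-gap}. Taking $w'=w^{\lambda'}$ now proves \eqref{eq-slope}.

Next we argue as in Borel's growth lemma. Define $\lambda_0=1<\lambda_1<\dots$ by $\Lambda(\lambda_i)=\Lambda(1)+iA$. By \eqref{eq-slope}, $\lambda_{i+1}$ exists whenever $\lambda_i\le3/2$, and $\eta_i:=\lambda_{i+1}-\lambda_i\le A/B\le\eps/4$. As long as $\eta_i<\eta_{i-1}/(1+\eps)$ at every step, the sequence stays below $1+(1+\eps)/4<3/2$. This cannot go on forever, since $\Lambda(3/2)$ is finite. Hence there is an $i\ge1$ with $\eta_i\ge\eta_{i-1}/(1+\eps)$. We put
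$$
\lambda:=\lambda_i\qquad\text{and}\qquad n:=TA/\eta_{i-1}\ge BT,
$$
and we define
\begin{multline*}
E'(M):=E\big(w^{\lambda_{i+1}},M-(1+\eps)TA\big)+E\big(w^{\lambda_{i-1}},M+(1-\eps)TA\big)\\
+\sum_{l=1}^\kappa x_l^{\lceil\eps n/\omega_l\rceil}E\big(w^\lambda,M-\eps n\big).
\end{multline*}
Let $b$ be a monomial with $w^\lambda(b)\le M$ which is not $(n,\eps)$-typical, and let $\sigma$ be admissible. Then the function $\sigma(b)$ lies in $E'(M)$. Indeed, if the length of $b$ exceeds $(1+\eps)^2n$, then $\sigma(b)$ lies in the first summand. If the length is less than $(1-\eps)n$, it lies in the second. If the exponent of $x_l$ is too large, it lies in the corresponding term of the last sum.

On the other hand,
$$
\frac1T\int_0^\infty\dim E'(M)\,e^{-M/T}\,dM\;\le\;\big(2e^{-\eps A}+\kappa e^{-\eps B}\big)Z(w^\lambda)\;<\;\frac{Z(w^\lambda)}{2J}.
$$
By the choice of $M_0$, there is an $M\in[0,M_0]$ with $J\dim E'(M)<\dim E(w^\lambda,M)$.

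For each admissible $\sigma$, the functions $\sigma(b)$ with $w^\lambda(b)\le M$ span $E(w^\lambda,M)$. Those with typical $b$ therefore span a subspace of codimension at most $\dim E'(M)$. Any $J$ such subspaces have a common non-zero element $\Psi$.
\end{proof}

\subsection{The product formula}
\label{product}

We use the following substitutions, written in terms of the series $\sigma(y)=\sum_j\sigma(y_j)z^j$. The integer $\ell$ is prime to $p$, so that $\binom{1/\ell}l$ is defined in $\FF_p$.
$$
\begin{array}{rcll}
\sigma_\ell(y)&=&\ell\sum_{l\ge1}\binom{1/\ell}l\,y^l&(1\le|\ell|\le L),\\[1ex]
\sigma'_\ell(y)&=&\ell\sum_{l\ge1}\binom{1/\ell}l\,x_1^{l-1}y^l&(1\le\ell\le L),\\[1ex]
\sigma_*(y)&=&(1+y)\,f_*/\wt f_*-1,\\[1ex]
\sigma'_*(y)&=&(x_2+y)\,(f_*-1)/(\wt f_*-1)-x_2.
\end{array}
$$
In the last two lines, the coefficients are lifted to $R$ by \eqref{eq-cj}. All of these substitutions are admissible, and there are at most $J:=3L+2$ of them. Take $n$ and $\Psi$ from Lemma~\ref{lem-aux}, for an $\eps$ to be fixed below, and choose $f\in X$ with $\Psi(f)\ne0$.

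Put $\mu_v:=\mu$ for $v=v_0$ and $\mu_v:=0$ otherwise. Put $\iota_v:=1$ if $v\notin\Phi$ and $f(v)\in\{0,1,\infty\}$, and $\iota_v:=0$ otherwise. Finally, set
$$
\rho_v:=\max\big(\ord_v(f-1),0\big)+\mu_v-\iota_v.
$$
We claim that, for every place $v$, one of our substitutions $\sigma$ satisfies
\begin{equation}
\label{eq-local}
\ord_v\sigma(y_j)(f)\ge\rho_v-jH_v\qquad\text{for all }j\ge1.
\end{equation}
Let $\pi$ be a uniformizer at $v$. We use \eqref{eq-H} and \eqref{eq-y} in each of five cases.

\smallskip
(i) If $v\notin\Phi$ and $f(v)\notin\{0,1,\infty\}$, then $\sigma_1=\mathrm{id}$ works.

(ii) Let $v\notin\Phi$ and $f=\pi^\ell h$ with $\ell\ne0$ and a unit $h$. The series
$$
(1+y)^{1/\ell}=(\wt\pi/\pi)\,(\wt h/h)^{1/\ell}
$$
has coefficients of order at least $-1$. So $\sigma_\ell$ works.

(iii) Let $v\notin\Phi$ and $\ord_v(f-1)=\ell>0$. As in (ii), the coefficients of $(1+uy)^{1/\ell}$ have order at least $-1$. The value of $\sigma'_\ell(y)$ is $\ell u^{-1}\big((1+uy)^{1/\ell}-1\big)$, whose coefficients have order at least $\ell-1$.

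(iv) Let $v\in\Phi$ and $f(v)\ne1$. The value of $\sigma_*(y_j)$ is $D_j(h-1)/h$ with $h=f/f_*$. By (a), it has order at least $\mu_v-jH_v$.

(v) Let $v\in\Phi$ and $f(v)=1$. The value of $\sigma'_*(y_j)$ is $u^{-1}D_j(h-1)/h$ with $h=(f-1)/(f_*-1)$. By (a), it has order at least $\ord_v(f-1)+\mu_v-jH_v$.

\smallskip
This proves \eqref{eq-local}. Let $D:=\sum_i(\eps n/\omega_i)\,(x_i(f))_\infty$. By \eqref{eq-heights}, this real divisor has degree $O(\eps nd)$. At each place $v$ we use the expression for $\Psi$ that belongs to the substitution chosen there, and we obtain
$$
\ord_v\Psi(f)\ge n\rho_v-3\eps n|\rho_v|-D_v-M_0H_v.
$$
The zeros of $f-1$ have total degree $d$. So (b) gives $\sum_v\rho_v\deg v\ge\rho d$, while $\sum_v|\rho_v|\deg v=O(d)$. Summation over all places yields
$$
0=\sum_v\ord_v\Psi(f)\cdot\deg v\;\ge\;nd\,\big(\rho-O(\eps)\big)-M_0\deg H.
$$
The implied constant depends only on $K$ and $H$. We fix $\eps$ so small that the bracket is at least $\rho/2$. Since $n\ge1$, $d\to\infty$, and $M_0$ does not depend on $\nu$, we have reached a contradiction. This proves Theorem~\ref{th-class}. \qed

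\subsection{Proof of Theorem \ref{th-abc}}
\label{proofABC}

We may assume that $s\le3d$, that $\eps<1/2$, and that $d$ is large. Let $L\ge3/\eps$. For each $f$ to be counted, let $\Phi$ consist of $\supp H$ and of those places above $0,1,\infty$ whose multiplicity is divisible by $p$ or larger than $L$. Let $a$ be the degree of $\Phi\setminus\supp H$.

At a point of multiplicity $\ell$, the different of the separable map $f$ has order at least $\ell-1$, and at least $\ell$ if $p\mid\ell$. By Riemann--Hurwitz, at most $s-d+2g-2$ geometric points above $0,1,\infty$ have a multiplicity divisible by $p$. At most $3d/L$ have a multiplicity larger than $L$. Hence
$$
a\le s-d+\eps d+2g.
$$
For given $a$, there are $O(q^a)$ choices for $\Phi$. Each of them consists of $O(d/\log d)$ places. The orders of $f$ and $f-1$ at these places have absolute sum at most $4d$, so there are $q^{o(d)}$ choices for them. We fix all these data.

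Let $\mu$ be the smallest integer with $\mu\deg v_0\ge s-a-d+2\eps d+2g$. Then $0<\mu\le4d$. If $f(v_0)\ne1$, we fix the class of $f$ modulo $1+\mathfrak m_{v_0}^\mu$, and otherwise we fix the class of $f-1$. There are at most $q^{\mu\deg v_0}$ choices. The identity
$$
\frac{f-1}{f'-1}-1=\Big(\frac f{f'}-1\Big)\frac{f'}{f'-1}
$$
shows that each resulting set satisfies (a). It satisfies (b) with $\rho=\eps$, since at most $s-a$ points above $0,1,\infty$ lie outside $\Phi$. By Theorem~\ref{th-class}, the total number of functions is at most
$$
\sum_aq^{\,a+\mu\deg v_0+o(d)}\le q^{\,s-d+2\eps d+o(d)}.
$$
Since $\eps$ was arbitrary, the theorem follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Platonic Coverings and Campana Points}
\label{coverings}

\subsection{Local conditions}
\label{conditions}

From now on, $\chi>0$ and $p\nmid m_0m_1m_\infty$. The latter condition is equivalent to $p\nmid N$. We denote by $K_v$ the completion at $v$ and by $\cO_v$ its ring of integers, and we put $q_v=q^{\deg v}$ and $|x|_v=q_v^{-\ord_vx}$. The multiplicities of $f\in\PP^1(K_v)$ at $P=0,1,\infty$ are the positive parts of the orders of $f$, $f-1$ and $1/f$.

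Let $S$ be a finite set of places, with non-empty compact open sets $\Omega_v\subseteq\PP^1(K_v)$ for $v\in S$. For $v\notin S$, let $\Omega_v$ consist of the points whose multiplicity at each $P$ is zero or at least $m_P$. Let $\cN(d)$ be the number of separable $f\in K$ of degree $d$ lying in every $\Omega_v$. Implied constants may depend on all these data.

\begin{theorem}
\label{th-campana}
There are an $\eta>0$ and a positive function $c(d)$ of period $N$ such that $\cN(d)=c(d)\,q^{\chi d}+O(q^{(\chi-\eta)d})$.
\end{theorem}

There are $O(q^{2d/p})$ inseparable functions of degree $d$, and $2/p<\chi$ if $p>N$. So Theorem~\ref{th-campanaIntro} is the case $S=\emptyset$.

The proof uses descent along a Galois covering, as in \cite{DG,Beu}. Over the integers, a single spherical Fermat equation is counted in \cite{AP}, and the sum over all twists is the heuristic of \cite{BVV}. Theorem~\ref{th-abc} is what allows us to carry out this summation.

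\subsection{The covering and its twists}
\label{twists}

There is a geometrically Galois covering $\varphi:\PP^1_k\to\PP^1_k$ of degree $N$ which is branched exactly over the points $P$, with indices $m_P$. Indeed, by \cite[XIII, 2.12]{SGA1}, the prime-to-$p$ fundamental group of $\PP^1_{\bar k}\setminus\{0,1,\infty\}$ modulo the $m_P$-th powers of the inertia groups is the triangle group of order $N$. The kernel is normal in the arithmetic fundamental group. The resulting extension of $\widehat\ZZ$ splits, so the covering descends to $k$. It has genus zero by Riemann--Hurwitz, and it is a projective line because $k$ is finite. Its deck transformations form a finite \'etale subgroup $G\subseteq\PGL_2$ over $k$.

Let $\tau\in H^1(K,G)$ be represented by a cocycle $(a_\sigma)$. The points of the twist $Y_\tau$ over $K$ or $K_v$ are the points of $\PP^1$ over the separable closure which are fixed by the twisted action $y\mapsto a_\sigma\sigma(y)$. By descent \cite[Ch.~2]{Sko}, each non-constant $f\in K$ lies in $\varphi(Y_\tau(K))$ for exactly one class $\tau=\tau(f)$, and it has $\#G_\tau(K)$ preimages there. Here $G_\tau$ is the inner twist of $G$.

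Assume that $Y_\tau(K)\ne\emptyset$. Then the conic $Y_\tau$ is the image of $\PP^1_K$ under some $\Gamma\in\GL_2(K^{\mathrm{sep}})$. Write $\varphi=(\varphi_0:\varphi_\infty)$ with coprime forms over $k$, and scale $\Gamma$ such that $\varphi_0\circ\Gamma$ and $\varphi_\infty\circ\Gamma$ have coefficients in $K$. We extend each $|\cdot|_v$ to the separable closure and use the maximum norm on vectors. Since $|e|_v^N=\max(|\varphi_0(e)|_v,|\varphi_\infty(e)|_v)$, we have
\begin{equation}
\label{eq-height}
\prod_v|e|_v=q^{\deg\varphi([e])/N}\qquad\text{for }0\ne e\in\Gamma K^2.
\end{equation}
Taking resultants shows that $(\det\Gamma)^{N^2}\in K^*$. Hence $\prod_v|\det\Gamma|_v=1$.

\subsection{Cells}
\label{cells}

A {\em cell} at $v$ consists of a lattice $\cO_ve_1\oplus\cO_ve_2$ in $\Gamma K_v^2$ and a set $B_v$. This set is either all of $Y_\tau(K_v)$ (a {\em full cell}) or $\{[e_1+xe_2]\mid x\in\cO_v\}$ (a {\em disc}). We require that all primitive lattice vectors which represent points of $B_v$ have the same norm $\beta_v$. Then all lattice vectors have norm at most $\beta_v$. The {\em radius} of the cell is $r_v:=|\det(e_1,e_2)|_v/\beta_v^2\le1$.

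\begin{lemma}
\label{lem-cells}
Let $Y_\tau(K)\ne\emptyset$, and put $\Omega_{\tau,v}:=Y_\tau(K_v)\cap\varphi^{-1}(\Omega_v)$.
\begin{enumerate}
\item[(i)] If $v\notin S$ and $\tau$ is unramified at $v$, then $\Omega_{\tau,v}=Y_\tau(K_v)$ is a full cell of radius $1$. The points of its image have multiplicity divisible by $m_P$ at each $P$.
\item[(ii)] If $v\notin S$ and $\tau$ is ramified at $v$, then $Y_\tau(K_v)$ is a disjoint union of two discs. Each of them meets $\Omega_{\tau,v}$ in a disc with the same $e_1$. Every point of $\varphi(Y_\tau(K_v))\setminus\{0,1,\infty\}$ has, at some $P$, a multiplicity not divisible by $m_P$.
\item[(iii)] If $v\in S$, then $Y_\tau(K_v)$ and $\Omega_{\tau,v}$ are disjoint unions of $O(1)$ discs, uniformly in $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inertia group at $v$ acts trivially on $G(\bar k)$. So the cocycle restricts to a homomorphism on it, whose image is cyclic because $p\nmid N$.

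(i) This homomorphism is trivial. Conics over finite fields have points, so $Y_\tau(K_v)$ is the image of $\PP^1(K_v)$ under an element of $\GL_2(\bar k)$. Hence it is a full cell of radius $1$. Its points are defined over an unramified extension, which gives the divisibility.

(ii) The twisted inertia action has exactly two fixed points $y_\pm\in\PP^1(\bar k)$, and the Galois group permutes them. The reduction of any point of $Y_\tau(K_v)$ is fixed by the twisted Galois action, so it is one of the $y_\pm$. Hence one of them, and therefore both, lie in $Y_\tau(K_v)$. Represent them by $e_\pm\in\Gamma K_v^2$. These vectors are multiples of independent constant vectors, so
$$
|xe_++x'e_-|_v=\max(|xe_+|_v,|x'e_-|_v).
$$
The points reducing to $y_+$ are the $y=[e_++xe_-]$ with $\varrho:=|xe_-|_v/|e_+|_v<1$. They form a disc. The point $y_+$ is a ramification point over some $P$, and $\varphi(y)$ has multiplicity $-m_P\log_{q_v}\varrho$ at $P$. So $y\in\Omega_{\tau,v}$ is equivalent to $\varrho\le q_v^{-1}$, which again defines a disc.

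Let $\xi$ be a coordinate over $\bar k$ with zero $y_+$ and pole $y_-$. Then $\varrho=|\xi(y)|_v$. Some inertia element multiplies $\xi(y)$ by a constant different from $1$. Since inertia fixes the residue classes of units, we have $\varrho\notin q_v^\ZZ$. The same arguments apply to $y_-$.

(iii) Every compact open subset of $Y_\tau(K_v)$ is a finite disjoint union of sufficiently small discs. Up to scaling and the isometric action of $G$, the situation depends only on the image of $\tau$ in $H^1(K_v,G)$. This set is finite because $p\nmid N$.
\end{proof}

We fix such decompositions, using the lattice $\Gamma\cO_v^2$ for all but finitely many $v$. A {\em box} is a product $B=\prod_vB_v$ of cells taken from them. We define
$$
\beta:=\prod_v\beta_v,\qquad d(B):=N\log_q\beta\in\ZZ/N\ZZ,\qquad\vol(B):=\prod_{B_v\text{ disc}}\frac{r_v}{1+q_v^{-1}}.
$$
With the class number $h_K$ and the zeta function $\zeta_K$, we put
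$$
c_K:=\frac{h_K\,q^{2-2g}}{(q-1)\,\zeta_K(2)}.
$$

\begin{lemma}
\label{lem-box}
Let $B$ be a box with $l$ discs, and let $d\ge1$. The number of $y\in Y_\tau(K)\cap B$ with $\deg\varphi(y)=d$ is zero unless $d\equiv d(B)$ modulo $N$. In that case it equals
$$
c_K\vol(B)\,q^{\chi d}+O\big(2^ld\,q^{\chi d/2}\big),
$$
uniformly in $\tau$ and $B$.
\end{lemma}

\begin{proof}
The lattices define a vector bundle $\cE$ of rank two on $C$ with $q^{\deg\cE}=\beta^2\prod_vr_v$. The points $y\in Y_\tau(K)$ correspond to its line subbundles $\cL_y$. By \eqref{eq-height},
$$
0\le\deg\varphi(y)/N\le\log_q\beta-\deg\cL_y,
$$
with equality on the right for $y\in B$. So all line subbundles have degree at most $\log_q\beta$. We must count those of degree $\log_q\beta-d/N$ whose fiber at each disc differs from the line of $e_2$. This gives the congruence.

Fix one of the $h_K$ line bundles $\cL$ of this degree. For a set $I$ of places with discs, let $\cE_I\subseteq\cE$ be obtained by multiplying $e_1$ by a uniformizer at these places. By inclusion and exclusion, the number of the subbundles in question which are isomorphic to $\cL$ is
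$$
\frac1{q-1}\sum_{I,D}(-1)^{\#I+\#\supp D}\big(q^{h^0(\cG)}-1\big),\qquad\cG:=\cE_I\otimes\cL^{-1}(-D).
$$
Here $D$ runs through the reduced effective divisors supported at the full cells.

Every line subbundle of $\cG$ has degree at most $d/N-\deg D$. So only the terms with $\deg D\le d/N$ contribute. If $h^1(\cG)\ne0$, then $\cG$ has a non-zero map to the canonical bundle, and looking at the kernel gives $h^0(\cG)\le g+1+d/N-\deg D$. In either case, Riemann--Roch yields
$$
q^{h^0(\cG)}-1=q^{\deg\cG+2-2g}+O\big(q^{d/N-\deg D}\big).
$$
Moreover, $q^{\deg\cG}=q^{\chi d-\deg I-2\deg D}\prod_vr_v$. The errors add up to $O(2^ld\,q^{d/N})$. Extending the sum of the main terms to all $D$ costs $O(2^lq^{d/N})$, and the complete sum is an Euler product giving the stated main term. Since $d/N=\chi d/2$, the lemma follows.
\end{proof}

\subsection{Summing over the twists}
\label{summing}

Let $n(\tau)$ be the total degree of the places outside $S$ at which $\tau$ ramifies. Let $\cN(d,n)$ be the contribution to $\cN(d)$ of the functions with $n(\tau(f))=n$. We estimate it in two ways.

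There are $O(q^n)$ ramification loci of degree $n$. The tame fundamental group of the complement of such a locus and $S$ is topologically generated by $2g+n+\deg S+1$ elements \cite[XIII, 2.12]{SGA1}. So there are $O((Nq)^n)$ classes with $n(\tau)=n$. For each of them with $Y_\tau(K)\ne\emptyset$, the set $\prod_v\Omega_{\tau,v}$ is a disjoint union of $O(2^n)$ boxes, each with at most $n+\#S$ discs. Summing over these classes and boxes, we define
$$
c_n(d):=c_K\sum_{n(\tau)=n}\ \frac1{\#G_\tau(K)}\sum_{d(B)\equiv d}\vol(B).
$$
With $A:=4Nq$, Lemma~\ref{lem-box} gives
\begin{equation}
\label{eq-small}
\cN(d,n)=c_n(d)\,q^{\chi d}+O\big(A^nd\,q^{\chi d/2}\big).
\end{equation}
Here the inseparable functions $f=f_1^p$ are absorbed by the error term. Indeed, Lemma~\ref{lem-cells} shows that $n(\tau(f_1))=n(\tau(f))$. Applying Lemma~\ref{lem-box} to the boxes of $\prod_vY_\tau(K_v)$, we see that there are $O(A^nd\,q^{\chi d/p})$ such functions $f_1$.

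Let $m:=\max_Pm_P$, and let $f$ be counted by $\cN(d,n)$. Every geometric point of $f^{-1}(P)$ outside $S$ has multiplicity at least $m_P$. By Lemma~\ref{lem-cells}(ii), the inequality is strict for $n$ points altogether. Hence $s(f)\le(1+\chi)d-n/m+\deg S$, and Theorem~\ref{th-abc} gives
\begin{equation}
\label{eq-large}
\cN(d,n)\ll_\eps q^{\chi d-n/m+\eps d}.
\end{equation}

Choose an integer $b\ge1$ with $Aq\le q^{\chi b/4}$, and put $\eps:=1/(2mb)$. Every residue class modulo $N$ contains a $d$ with $bn<d\le bn+N$. Comparing \eqref{eq-small} and \eqref{eq-large} for this $d$ shows that $c_n(d)\ll q^{-n/(2m)}$, and by periodicity this holds for all $d$. Thus
$$
c(d):=\sum_{n\ge0}c_n(d)
$$
converges. Using \eqref{eq-small} for $n\le d/b$ and \eqref{eq-large} for $n>d/b$, we arrive at
$$
\cN(d)=c(d)\,q^{\chi d}+O\big(d\,q^{3\chi d/4}+q^{\chi d-d/(2mb)}\big).
$$

\subsection{Positivity}
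\label{positivity}

By weak approximation, some $f_1\in K$ lies in $\Omega_v$ for all $v\in S$. For any place $v'$ of large degree, Riemann--Roch provides a function which has a simple pole at $v'$, has no other pole, and vanishes to a high order along $S$. Adding it to $f_1$, we obtain a function $f_0$ of degree $\deg f_1+\deg v'$ which still satisfies the conditions at $S$. Places of all large degrees exist, so we can arrange that $\deg f_0\equiv d$ modulo $N$.

Let $\tau=\tau(f_0)$, and let $[e]\in Y_\tau(K)$ be a preimage of $f_0$. For $v\in S$, let $B_v$ be the disc of $\Omega_{\tau,v}$ containing $[e]$. For ramified $v\notin S$, let $B_v$ be the disc of $\Omega_{\tau,v}$ with the same reduction as $[e]$. Then $\beta_v\in|e|_v\,q_v^\ZZ$ for all $v$. By \eqref{eq-height}, this box satisfies $d(B)\equiv d$. Hence $c(d)>0$, and Theorem~\ref{th-campana} is proved. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
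\section{Examples}
\label{examples}

\subsection{Triples with small radicals}
\label{exMazur}

Let $K=k(t)$. The upper bound in Corollary~\ref{cor-mazur} is Theorem~\ref{th-abc}. For the lower bound we force large powers to divide $a$, $b$ and $c$, as is done over the integers in \cite{Kan}.

For effective divisors $D_0,D_1,D_\infty$ with disjoint supports, let $\cS\subseteq\bigoplus_P\cO(-D_P)$ be the sheaf of triples with $a_0+a_1=a_\infty$. Write $\cS\cong\cO(-e_1)\oplus\cO(-e_2)$ with $e_1\le e_2$, so that $e_1+e_2=\sum_P\deg D_P$. Put $l:=\lfloor d^{1/3}\rfloor$. Starting from $D_P=0$, we repeatedly add $l\,[v]$ to one of the $D_P$, where $v$ is a new place of degree $l$. As long as the degrees are $O(d)$, the places can be chosen so as to preserve the inequality
$$
e_2\le\max\Big(\max_P\deg D_P,\ \frac{e_1+e_2}2+l^2\Big).
$$
Indeed, if the coordinate $a_P$ is non-zero on $\cO(-e_1)$, then it has $O(d)$ zeros, and we choose $v$ away from them. The new sheaf is an extension of $\cO(-e_2)$ by $\cO(-e_1-l^2)$. Otherwise, $\cO(-e_1)$ is the kernel of the surjection $a_P:\cS\to\cO(-D_P)$, and the new sheaf is an extension of $\cO(-D_P-l[v])$ by $\cO(-e_1)$.

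For a small $\eps>0$, we stop when $\deg D_P=(1-\alpha_P+\eps)d+O(l^2)$ for all $P$. We have used $O(l)$ places, and $e_2\le(1-\eps)d$ because $\alpha>1$ and $\alpha_P>0$. The sections of $\cS(d)$ are pairs of binary forms of degree at least $\eps d$. A positive proportion of these pairs are coprime, and the sections are equidistributed modulo any divisor of degree $2l$.

So the proportion of sections for which $a_0$ and $a_\infty$ have a common zero on some $D_P$ is $O(lq^{-l})$. The proportion for which their Wronskian vanishes at a further fixed place of degree $l$ is $O(q^{-l})$. Hence a positive proportion of the sections give a separable function $f=a_0/a_\infty$ of degree $d$. It satisfies
$$
s_P(f)\le d-\deg D_P+O(l^2)\le\alpha_Pd.
$$
Each $f$ arises at most $q-1$ times, and there are $q^{2d+2-e_1-e_2}=q^{(\alpha-1-3\eps+o(1))d}$ sections. This proves Corollary~\ref{cor-mazur}. It also shows that the exponent $s-d$ in Theorem~\ref{th-abc} cannot be improved. \qed

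\subsection{Three squareful forms}
\label{exSquareful}

We return to Example~\ref{ex-squareful}, with $K=k(t)$, $q$ odd and $S=\emptyset$. For $\varphi$ we take the map $(x:y:z)\mapsto(x^2:z^2)$ on the conic $x^2+y^2=z^2$, so that $G=(\ZZ/2\ZZ)^2$ and $N=4$. The twists are the conics $ax^2+by^2=z^2$ with $a,b\in K^*/K^{*2}$. Such a twist ramifies on the set $U(a,b)$ of places where $a$ or $b$ has odd order.

At each of these places, the two discs of $\Omega_{\tau,v}$ have radius $q_v^{-3/2}$. Since $c_K=q-q^{-1}$, we obtain
$$
\sum_{d\bmod4}c(d)=\frac{q^2-1}{4q}\,\sum_{(a,b)}\ \prod_{v\in U(a,b)}\frac2{\sqrt{q_v}\,(q_v+1)},
$$
where the sum runs over the pairs whose conic has a $K$-rational point. This sum over conics is the counterpart of the constant conjectured over the integers in \cite{BVV}.

\end{document}
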